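# Flexibly Fillable Contact Manifolds Are Not Orderable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the boundary of every flexible Weinstein domain of dimension at least 6 admits a contractible positive loop of contactomorphisms. This confirms an expectation of Hedicke and Shelukhin. It also disproves, in every dimension at least 5, the conjecture of Eliashberg, Kim and Polterovich that a Weinstein filling with non-zero middle homology forces orderability. Further, non-orderability is preserved by connected sums in dimension at least 5, and by all flexible Weinstein cobordisms between contact manifolds of dimension at least 9.

## 1. Introduction

A closed contact manifold is *orderable*, in the sense of Eliashberg and Polterovich [EP], if it has no contractible positive loop of contactomorphisms. Cosphere bundles are orderable [EKP, CN], and so are all boundaries of Liouville domains with non-zero symplectic homology [AM, CCD]. Weigel [W] proved that in dimension at least 7 a Liouville-fillable contact structure can be changed inside a Darboux ball so that it has no positive loop at all.

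Non-orderable examples are harder to find. Eliashberg, Kim and Polterovich [EKP] constructed contractible positive loops on the ideal boundary of $V\times\mathbb C^2$, for any Liouville manifold $V$. Hedicke and Shelukhin [HS] did so for the tight $S^1\times S^2$ and for boundaries of subcritical Weinstein domains of dimension at least 6. Hedicke [H] recently did so for an overtwisted three-sphere.

For Weinstein domains with critical handles there have been two conflicting predictions. Conjecture 6.1 of [EKP] asserts that a contact manifold with a Weinstein filling $W^{2n}$ satisfying $H_n(W)\neq0$ is orderable. Hedicke and Shelukhin [HS, §1.2] expected instead that boundaries of flexible domains are never orderable. Our main result confirms the second prediction.

**Theorem 1.1.** *Let $W$ be a flexible Weinstein domain of dimension $2n\ge6$. Then $\partial W$ admits a contractible positive loop of contactomorphisms. That is, $\partial W$ is not orderable.*

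**Corollary 1.2.** *Every Weinstein domain of dimension at least 6 carries a Weinstein structure, in the same almost symplectic class, whose boundary is not orderable. In particular, Conjecture 6.1 of [EKP] fails in every odd dimension at least 5.*

Together with [W], this shows that the smooth manifold underlying any Weinstein domain of dimension at least 8 has two Liouville structures of opposite behaviour. The boundary of one has a contractible positive loop, and the boundary of the other has no positive loop. So the topology of a filling does not decide orderability.

The same method gives a surgery theorem for arbitrary non-orderable manifolds.

**Theorem 1.3.** *Let $X$ be a flexible Weinstein cobordism of dimension $2n\geq6$ from $Y_-$ to $Y_+$, built from handles of index at most $2n-5$. If every component of $Y_-$ is non-orderable, then so is every component of $Y_+$.*

The index condition is automatic for $n\ge5$. It allows all subcritical handles for $n=4$, and connected sums for $n=3$. We do not know whether it is necessary. Flexibility is necessary, since the orderable manifold $ST^*S^n$ is obtained from the standard sphere by one Legendrian surgery.

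Here is an outline of the proofs. Following Uljarević [U1, U2], we call a compact set *immaterial* if some contractible loop of contactomorphisms is negative on it. If the complement of an immaterial set can be squeezed by contact isotopies, then the manifold is not orderable. This step is close to the use of page skeleta by Courte and Massot [CoM] and in [HS]. Those papers rely on a loose skeleton in the manifold under study. We use a skeleton of the manifold *before* surgery, together with two new sources of immaterial sets, both constructed in Section 3.

**Proposition 1.4.** *A loose Legendrian link of spheres has a neighbourhood, in which it is still loose, that becomes immaterial after surgery on the link.*

**Proposition 1.5.** *A compact set of codimension at least two can be added to any immaterial set after a smooth isotopy supported away from that set.*

The first statement should be compared with Liu's positive loops of loose Legendrians [L]. The difference is that our loop lives in the surgered manifold and is negative on the belt spheres. The second is related to Uljarević's result for transverse circles [U1] and to the positive loops of non-Legendrian submanifolds found by Dimitroglou Rizell and Sullivan [DS].

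The two propositions produce an immaterial set containing loose charts for the attaching link and the trace of a smooth isotopy of it. Murphy's $h$-principle then moves the link inside this set, without disturbing the complement. Once the link is next to the skeleton, the complement can be squeezed. This gives the criterion of Section 4, from which both theorems are deduced in Section 5. The general position argument needed for Theorem 1.3 is in the appendix.

## 2. Preliminary Notions

Contact manifolds are cooriented and, unless stated otherwise, have dimension $2n-1\ge5$. The letter $Y$ always denotes a closed one. The Hamiltonian of a path $k_t$ of contactomorphisms is defined by $h_t(k_t(x))=\alpha(\partial_tk_t(x))$, where $\alpha$ is a contact form. If $k^*\alpha=\kappa\alpha$, put $k_*h=(\kappa h)\circ k^{-1}$. A product $k_tk'_t$ has Hamiltonian

$$h_t+(k_t)_*h'_t. \tag{2.1}$$

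In particular, right multiplication by a fixed contactomorphism does not change the Hamiltonian.

Let $\widetilde{\mathcal G}$ be the universal cover of the identity component of the contactomorphism group of $Y$. As in [EP], write $f\le g$ if $gf^{-1}$ is represented by a path with non-negative Hamiltonian. This relation is transitive and bi-invariant. By (2.1), an inequality between Hamiltonians gives the same inequality between the elements they generate.

An element is *dominant* if it is represented by a path with positive Hamiltonian. Anything above a dominant element is dominant, and $Y$ is non-orderable exactly when the identity is dominant. For disconnected $Y$, this means that all components are non-orderable. An element is *supported* in a set if some representing path is.

**Lemma 2.1.** *Suppose that $f\in\widetilde{\mathcal G}$ is dominant, and that for every $\delta>0$ some conjugate of $f$ is generated by a Hamiltonian at most $\delta$. Then $Y$ is not orderable.*

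*Proof.* Let $R_t\in\widetilde{\mathcal G}$ be the Reeb flow. Choose $a>0$ with $R_a\le f$, then $\psi$ with $\psi f\psi^{-1}\le R_{a/2}$, then $C$ with $\psi^{\pm1}\le R_C$. For all $m\geq1$,
$$R_{ma}\le f^m=\psi^{-1}(\psi f\psi^{-1})^m\psi\le R_{2C+ma/2}.$$
For large $m$, the identity therefore lies above the dominant element $R_{ma/2-2C}$. ∎

**Definition 2.2.** A compact subset $A$ of a contact manifold $\Omega$ is *immaterial in $\Omega$* if there is a smooth family $k_u$, $u\in D^2$, of contactomorphisms supported in a fixed compact subset of $\Omega$, whose boundary loop $k_{e^{it}}$ has negative Hamiltonian on $A$ for all $t$.

Uljarević uses positive loops, which is equivalent by reversing time. Compact subsets and small compact neighbourhoods of immaterial sets are immaterial. If two sets are immaterial in disjoint open sets, their union is immaterial.

**Lemma 2.3.** *If $A\subset Y$ is immaterial, there is a dominant element supported in $Y\setminus A$.*

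*Proof.* Let $k_t$ be the boundary loop, normalized to start at the identity, and let $h_t$ be its Hamiltonian. Choose $F\ge0$ vanishing near $A$ with $F>h_t$ for all $t$. The flow $f_t$ of $F$ is homotopic to $k_t^{-1}f_t$, whose Hamiltonian $(k_t^{-1})_*(F-h_t)$ is positive. ∎

**Lemma 2.4.** *Let $k_u$, $u\in D^2$, be a family of contactomorphisms of $\Omega$ with $k_0=\mathrm{id}$, not necessarily compactly supported. If its boundary loop is negative on a compact set $A$, then $A$ is immaterial in every neighbourhood of $\bigcup_u k_u^{-1}(A)$.*

*Proof.* Multiply the Hamiltonians of the isotopies $r\mapsto k_{ru}^{-1}$, $r\in[0,1]$, by a fixed cut-off function equal to 1 near this union. The resulting time-one maps $l_u$ agree with $k_u^{-1}$ near $A$. Hence the boundary loops of $l_u^{-1}$ and $k_u$ have the same Hamiltonian on $A$. ∎

### 2.1. Surgery and $h$-principles

An *attaching link* $\Lambda\subset Y$ is either a framed isotropic sphere of dimension at most $n-2$, or a Legendrian link of parametrized spheres. We write $Y(\Lambda)$ for the result of Weinstein surgery. It is obtained from $Y\setminus\Lambda$ by adding the belt spheres. If $U$ contains a neighbourhood of $\Lambda$, then $U(\Lambda)$ denotes the union of $U\setminus\Lambda$ and the belt spheres.

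Surgery is local, and is natural under contact embeddings up to contactomorphisms supported arbitrarily near the belt spheres. In particular, a contact isotopy supported in $U$ and taking $\Lambda$ to $\Lambda'$ induces a contactomorphism $Y(\Lambda)\to Y(\Lambda')$ equal to the identity on $Y\setminus U$.

A Legendrian is *loose in $U$* if each component has a loose chart in $U$ that misses the other components. An isotropic submanifold is *flexible in $U$* if it is either subcritical or a Legendrian that is loose in $U$. We use the following $h$-principles of Gromov and Murphy. See [M, Theorem 1.2] and [CE, Chapter 7], and [CoM, §2.3] for the relative form.

**Theorem 2.5.** *Let $\Omega$ be a contact manifold of dimension at least 5.*

*(a) Let $\Lambda$ be a properly embedded isotropic submanifold with finitely many components, flexible in $\Omega$. Let $g_t$ be a compactly supported smooth isotopy of $\Omega$, and let $U$ be an open set containing $g_1(\Lambda)$. Then there is a compactly supported contact isotopy $\psi_t$ such that $\psi_1(\Lambda)$ lies in $U$ and is flexible in $U$.*

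*(b) A closed formal Legendrian is formally isotopic, within any neighbourhood of itself, to a Legendrian that is loose in that neighbourhood.*

*(c) Formally isotopic closed loose Legendrian links are related by a compactly supported contact isotopy.*

### 2.2. Skeleta

An *isotropic complex* is a compact set $L$ with a filtration $\varnothing=L_0\subset\dots\subset L_m=L$ by compact sets, such that each stratum $L_j\setminus L_{j-1}$ is an isotropic submanifold. It is *subcritical* if all strata have dimension at most $n-2$. It is *loose* if it is the union of a subcritical complex $L^{\rm sub}$ and a Legendrian with finitely many components that is properly embedded and loose in $Y\setminus L^{\rm sub}$.

**Definition 2.6.** A *pair of skeleta* in $Y$ consists of disjoint isotropic complexes $L_-,L_+$ with the following properties.

1. There is a contact flow $\phi_t$ preserving $L_\pm$ which, for all large $t$, takes any given compact subset of $Y\setminus L_-$ into any given neighbourhood of $L_+$.
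2. $L_+$ has a compact neighbourhood $\mathcal P\subset Y\setminus L_-$ of the form $(P\times[-\epsilon,\epsilon],\,dz+\lambda_P)$, where $P$ is a Liouville domain.

Taking complements in (1), the backward flow takes compact subsets of $Y\setminus L_+$ into any neighbourhood of $L_-$. We write $V_P$ for the Liouville field of $P$. The flow of $-z\partial_z-V_P$ maps $\mathcal P$ into itself and multiplies its contact form by $e^{-t}$.

Every closed contact manifold has a supporting open book with Weinstein pages [G, BCHH], and the skeleta of two pages form a pair of skeleta ([CoM, §3], [HS, §2.4]). This is needed only for Theorem 1.3. For Theorem 1.1 the following explicit case suffices. We give $\mathbb C$ the coordinate $w=x+iy$ and the Liouville form $\frac12(x\,dy-y\,dx)$.

**Lemma 2.7.** *Let $P^{2n-2}$ be a Weinstein domain and let $Y$ be the ideal boundary of $\widehat P\times\mathbb C$. Then $L_\pm=\operatorname{Skel}(P)\times\{\pm1\}$ is a pair of skeleta. If $P=D^*S^{n-1}$, the flow fixes $L_\pm$ pointwise.*

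*Proof.* Choose a proper function $\varphi\ge0$ on $\widehat P$ that vanishes on $P$ and satisfies $V_P\varphi>0$ elsewhere. Put $F=\varphi+|w|^2$ and identify $Y$ with $\{F=1\}$. Let $V$ be the Liouville field of the product, let $\iota_{X_F}\omega=-dF$, and put $\nu=dF(V)=|w|^2+V_P\varphi>0$. The contact vector field with Hamiltonian $-y$ is
$$X=\partial_x-\frac{y}{2\nu}X_F-\frac{2x}{\nu}V,\qquad\text{and}\qquad dx(X)=\frac{2y^2+V_P\varphi}{\nu}.$$
Thus $x$ increases strictly along $X$ except on $\{x=\pm1\}=P\times\{\pm1\}$, where $X=\mp2V_P$.

It follows that every orbit outside $L_-$ enters the forward-invariant set $\{x>0\}$. It also follows that the maximal invariant subset of $\{x\ge0\}$ is $L_+$. This gives (1) and the last assertion. For (2), note that $Y\cap\{w\ne0\}$ is $\widehat P\times S^1$ with contact form $\lambda_P+\frac12d\theta$, where $\theta=\arg w$. ∎

A Legendrian that crosses an $(n-1)$-handle once is loose [CaM, CMP]. We need a version of this fact that locates the loose chart.

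**Lemma 2.8.** *Let $D=I\times D'\subset\mathbb R^{n-1}$ be an open cube, with coordinates $(q_1,q')$. In the ideal boundary of $T^*D\times\mathbb C$, the Legendrian $\{p=0,\ w>0\}$ has a compact loose chart inside*
$$Q=\{w\ne0\}\cup\{p_1<0\}.$$

*Proof.* The ideal boundary is the quotient of $\{(p,w)\ne0\}$ by the flow $(p,w)\mapsto(e^tp,e^{t/2}w)$. We have $Q=Q^3\times T^*D'$, where $Q^3$ is defined in the same way from $(q_1,p_1,w)$. The contact form is $\alpha_3-p'dq'$, where $\alpha_3$ is any contact form on $Q^3$. The Legendrian is $\ell\times D'$ with $\ell=\{p_1=0,w>0\}$. Since $T^*D'$ contains arbitrarily large polydiscs, it suffices to show that $\ell$ is stabilized in $Q^3$.

On $\{w\neq0\}$, normalize $w=e^{i\theta}$, so that the form is $\frac12d\theta-p_1dq_1$. For any compactly supported function $\gamma$, the arc $\ell$ is isotopic to the graph $\theta=\gamma(q_1)$, $p_1=\frac12\gamma'(q_1)$. Choose $\gamma$ to decrease linearly through many multiples of $2\pi$ on a subinterval.

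On $\{p_1<0\}$, normalize $p_1=-1$ and put $z=q_1+xy/2$, so that the form is $dz-y\,dx$. The chosen part of the graph becomes a helix on which $(x,y)$ runs repeatedly around a circle centred at the origin. Along it $z$ is monotone and $x$ oscillates. Its front is therefore a sequence of zigzags. ∎

## 3. Immaterial Sets

### 3.1. Sets of codimension two

**Lemma 3.1.** *Let $A\subset Y$ be immaterial, and let $C$ be a compact subset of a contact submanifold $M$ of codimension two. Then $A\cup C$ is immaterial.*

*Proof.* By adding one piece of $C$ at a time, we may assume that $C$ lies in a chart with contact form $\alpha_M+\frac12(x\,dy-y\,dx)$, in which $M=\{w=0\}$. Let $\Theta_t$ be the rotation of $w$. Its Hamiltonian is $\mu=|w|^2/2$.

Let $k_t$ be a contractible loop whose Hamiltonian $h_t$ is negative on $A$. Choose an open neighbourhood $N$ of $A$ such that $h_t<0$ on $\overline N$ for all $t$, and put $C'=C\setminus N$. Let $\chi$ be a cut-off function equal to 1 near $C'$, supported in a rotation-invariant open set disjoint from $A$.

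Let $\tau$ be the flow of the Hamiltonian $\chi x$ for a small positive time. Then $\tau^{-1}(C')\cap M=\varnothing$. The loop
$$\sigma_t=\Theta_t\,\tau\,\Theta_{-t}\,\tau^{-1}$$
is contractible, $C^0$-small, and supported away from $A$. By (2.1), its Hamiltonian is $h'_t=\mu-(\Theta_t\tau)_*\mu$. On $M$ this equals $-\tau_*\mu$. Hence $h_t'\le0$ on $A\cup C$ and $h'_t<0$ on $C'$.

For a positive integer $m$, the loop $\sigma_{mt}k_t$ has Hamiltonian $mh'_{mt}+(\sigma_{mt})_*h_t$. If $\tau$ is small enough, the second term is negative on $\overline N$, so the sum is negative on $(A\cup C)\cap\overline N$. The second term is bounded independently of $m$, so the sum is negative on $C'$ for large $m$. ∎

**Corollary 3.2.** *The union of an immaterial set and a subcritical isotropic complex is immaterial.*

*Proof.* An isotropic submanifold of dimension at most $n-2$ is locally contained in a contact submanifold of codimension two. If $A\cup L_{j-1}$ is immaterial, so is a compact neighbourhood $A'$ of it. The set $L_j\setminus\operatorname{int}A'$ is a compact subset of one stratum, so Lemma 3.1 adds it in finitely many steps. ∎

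We say that a set has *dimension at most $d$* if it lies in a countable union of smooth images of manifolds of dimension at most $d$. The following is the precise form of Proposition 1.5. Its proof uses the Federer–Fleming idea of pushing a set onto the skeleton of a grid.

**Proposition 3.3.** *Let $A\subset Y$ be immaterial, and let $\Gamma\subset Y$ be a compact set of dimension at most $2n-3$. Then there is a smooth isotopy $g_t$, supported in $Y\setminus A$, such that $A\cup g_1(\Gamma)$ is immaterial.*

*Proof.* Call a coordinate chart *good* if all its coordinate planes of codimension two are contact submanifolds. Good charts exist near every point. Indeed, $(\eta,\eta')\mapsto\alpha\wedge(d\alpha)^{n-2}\wedge\eta\wedge\eta'$ is a non-zero skew form on each cotangent space. It is therefore non-zero on every pair from a generic basis, and this condition is open.

Write $\Gamma$ as a finite union of compact pieces, each in a good chart. It suffices to treat one piece by an arbitrarily $C^0$-small isotopy, since we can then add its image to $A$ and pass to the next piece. So assume that $\Gamma$ lies in a good chart with coordinates $x_i$.

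Choose a compact neighbourhood $A_1$ of $A$ and a compact neighbourhood $A_2$ of $A_1$, with $A_2$ immaterial. Let $\chi\ge0$ be supported in the chart and away from $A$, and equal to 1 near $\Gamma\setminus\operatorname{int}A_1$. For $\delta>0$, consider
$$X=-\sum_i\sin(2\pi x_i/\delta)\,\partial_{x_i}.$$
Under its flow each coordinate converges to a multiple of $\delta$, unless it is an odd multiple of $\delta/2$. The points where all but at most one of the coordinates are such odd multiples form a family of lines. The projections of $\Gamma$ to the coordinate hyperplanes have measure zero. So, after translating the coordinates, these lines miss $\Gamma$.

The flow of $\chi X$ keeps each point in its closed grid cube. For small $\delta$ it is therefore $C^0$-small, keeps $\Gamma\cap A_1$ inside $A_2$, and agrees with the flow of $X$ on $\Gamma\setminus\operatorname{int}A_1$. On the latter set, at least two coordinates of each point converge to multiples of $\delta$, uniformly by compactness.

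Let $C$ be the union of the codimension two faces of the cubes meeting $\Gamma$. After a long time, the image of $\Gamma$ lies in any prescribed neighbourhood of $A_2\cup C$. By Lemma 3.1, a small such neighbourhood is immaterial. ∎

### 3.2. Flexible handles

We regard contact Hamiltonians as homogeneous functions on the symplectization. Suppose that $c=\{a,b\}$ Poisson commutes with $a$ and $b$, and that all linear combinations of $a$ and $b$ have complete flows. Let $k_u$ be the time-one map of $u_1a+u_2b$.

In a two-step nilpotent Lie algebra, the logarithmic derivative of $\exp X_t$ is $\dot X_t+\frac12[X_t,\dot X_t]$. Hence the boundary loop of $k_u$ has Hamiltonian $-a\sin t+b\cos t\pm c/2$. Reversing the circle if necessary, we obtain a family with $k_0=\mathrm{id}$ whose boundary loop has Hamiltonian
$$h_t\le|a|+|b|-c/2.\tag{3.1}$$

Let $S$ be the standard contact sphere, viewed as the space of rays in $\mathbb R^n_x\times\mathbb R^n_y$. Put $Jx=(-x_2,x_1,0,\dots,0)$, and for $\epsilon>0$ let $E_\epsilon=\{y=\epsilon Jx\}$.

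**Lemma 3.4.** *Every compact subset of $S\setminus E_\epsilon$ is immaterial in $S\setminus E_\epsilon$.*

*Proof.* The subspace $E_\epsilon$ is the sum of a symplectic plane in $\mathbb R^4$ and the $(x_3,\dots,x_n)$-plane. Choose linear Darboux coordinates $(\xi_1,\eta_1)$ on the symplectic plane and $(\xi_2,\eta_2)$ on its symplectic complement in $\mathbb R^4$. The function
$$G=\xi_2^2+\eta_2^2+y_3^2+\dots+y_n^2$$
is positive exactly off $E_\epsilon$, and it Poisson commutes with $\xi_1$ and $\eta_1$.

For $R>0$, put $a=R\xi_1\sqrt G$ and $b=R\eta_1\sqrt G$. These are smooth and homogeneous of degree two off $E_\epsilon$, and $c=R^2G$. The flow of a linear combination of $a$ and $b$ preserves $G$. It translates $(\xi_1,\eta_1)$ and moves the other variables along the linear flow of $G$, so it is complete. For large $R$, the right side of (3.1) is negative on any given compact set. Now apply Lemma 2.4. ∎

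**Lemma 3.5.** *The belt sphere of a handle of index $1\le k\le n-1$ is immaterial in each of its neighbourhoods.*

*Proof.* Let $\mathcal H=\{|p|^2+|w|^2=1\}\subset T^*\mathbb R^k\times\mathbb C^{n-k}$, with the restriction $\alpha$ of the product Liouville form $\lambda$, and let $B=\{q=0\}$. Gray stability for the forms $\lambda-s\,d(p\cdot q)$, $0\le s\le1$, identifies a neighbourhood of the belt sphere with a neighbourhood of $B$. Rescaling $q$ moves any compact subset of $\mathcal H$ arbitrarily close to $B$. So it suffices to show that $B$ is immaterial in $\mathcal H$.

Let $\Theta_t$ be the rotation of $w_1$, with Hamiltonian $\mu=|w_1|^2/2$. Put $K=\{|q|\le1\}$ and $M=\{\mu=0\}$. Apply (3.1) to $a=Rq_1\mu$ and $b=4p_1$, for which $c=4R\mu$ and all the flows are complete. We obtain a contractible loop $k_t$ with Hamiltonian $h_t\le4-R\mu$ on $K$.

As in Lemma 3.1, choose a small compactly supported $\tau$ with $\tau(M\cap K)\cap M=\varnothing$, and put $\sigma_t=\Theta_{-t}\tau\Theta_t$. This loop is contractible, and $B\subset\sigma_t(K)$ for all $t$. For $v\in M\cap K$ we have $\alpha(\partial_t\sigma_t(v))=-\mu(\tau v)<0$. Hence there is $\delta>0$ such that $\alpha(\partial_t\sigma_t(v))\le-\delta$ whenever $v\in K$ and $\mu(v)\le\delta$.

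At the point $\sigma_{mt}(v)$, the Hamiltonian of $\sigma_{mt}k_t$ is
$$m\,\alpha(\dot\sigma_{mt}(v))+\kappa_{mt}(v)\,h_t(v),$$
where $\kappa_t$ is the conformal factor of $\sigma_t$. For large $m$, this is negative on $K\cap\{\mu\le\delta\}$, whatever the value of $R$. For large $R$ it is then negative on the rest of $K$. Lemma 2.4 finishes the proof. ∎

The next statement contains Proposition 1.4.

**Proposition 3.6.** *Let $\Lambda$ be an attaching link that is flexible in an open set $\Omega\subset Y$. Then $\Lambda$ has an open neighbourhood $U$, relatively compact in $\Omega$, such that $\Lambda$ is flexible in $U$ and $\overline U(\Lambda)$ is immaterial in $\Omega(\Lambda)$.*

*Proof.* The subcritical case follows from Lemma 3.5. In the Legendrian case we construct a model and then embed it.

*Step 1: a non-Legendrian sphere.* Let $Y_0$ be the ideal boundary of $T^*S^{n-1}\times\mathbb C$. Let $\Lambda_0$ and $Z_0$ be the zero sections of the pages $\theta=0$ and $\theta=\pi$. Surgery on $\Lambda_0$ changes the monodromy to a Dehn twist. Thus $Y_0(\Lambda_0)$ is the standard sphere $S$, and $Z_0$ becomes the standard Legendrian unknot $\{y=0\}$; see [vK] or [CMP, §6]. Use this to identify $Z_0$ with the unit sphere in $\mathbb R^n$. Put $\beta=q_1dq_2-q_2dq_1$ and
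$$\Sigma_\epsilon=\{p=\epsilon\beta,\ \theta=\pi\}\subset Y_0.$$

On $S\setminus\{x=0\}$, the coordinates
$$q=x/|x|,\qquad z=x\cdot y/(2|x|^2),\qquad p=y/|x|-2zq$$
identify the contact structure with $\ker(dz-p\,dq)$ on $J^1S^{n-1}$. In these coordinates $S\cap E_\epsilon=\{p=\epsilon\beta,\ z=0\}$.

Standard neighbourhoods of a Legendrian are unique up to isotopy. So for small $\epsilon$, the pair $(Y_0(\Lambda_0),\Sigma_\epsilon)$ is contactomorphic to $(S,S\cap E_\epsilon)$. Moreover, all the $\Sigma_\epsilon$ are contact isotopic away from $\Lambda_0$, by a cut-off version of the scaling of $(p,\theta-\pi)$. By Lemma 3.4, for every $\epsilon>0$, all compact subsets of $Y_0(\Lambda_0)\setminus\Sigma_\epsilon$ are immaterial in that open set.

*Step 2: a loose chart missing it.* Choose a coordinate cube $D\subset S^{n-1}$ such that $\beta(\partial_{q_1})>0$ on $\overline D$, where $q_1$ now denotes the first coordinate of the cube. Lemma 2.8 gives a compact loose chart for $\Lambda_0$ in the set $Q$ over $D$.

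Over $\overline D$, the points of $\Sigma_\epsilon$ are represented by $(p,w)=(\beta,-\epsilon^{-1/2})$. As $\epsilon\to\infty$ they converge to points with $w=0$ and $p_1>0$, which lie outside $Q$. So we can fix $\epsilon$ for which $\Sigma=\Sigma_\epsilon$ misses the loose chart.

Let $U_0$ be a neighbourhood of $\Lambda_0$ and its loose chart, relatively compact in $Y_0\setminus\Sigma$. By Step 1, there is an open set $\Omega_0\supset\overline U_0$, also relatively compact in $Y_0\setminus\Sigma$, such that $\overline U_0(\Lambda_0)$ is immaterial in $\Omega_0(\Lambda_0)$.

*Step 3: embedding $\Omega_0$ in a jet space.* The sphere $Z_0$ is smoothly isotopic to $\Sigma$ within its page. By Theorem 2.5(b), there is a Legendrian $Z'$, contained and loose in $Y_0\setminus\overline\Omega_0$, which is formally isotopic to $Z_0$ in $Y_0\setminus\Lambda_0$. The link $(\Lambda_0,Z')$ is then loose.

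The involution $j(w)=-w$ exchanges $\Lambda_0$ and $Z_0$. Hence $(jZ',Z_0)$ is also a loose link, and $jZ'$ is formally isotopic to $\Lambda_0$ in $Y_0\setminus Z_0$. Both links are formally isotopic to $(\Lambda_0,Z_0)$. By Theorem 2.5(c), there is a contactomorphism $\Psi$ with
$$\Psi(\Lambda_0)=jZ',\qquad\Psi(Z')=Z_0.$$

Thus $\Psi(\overline\Omega_0)$ misses $Z_0$. Let $\mathcal J$ be any standard neighbourhood of $\Lambda_0$. For large $T$, the map $\phi_T$ of Lemma 2.7 fixes $\Lambda_0$ and takes into $\mathcal J$ both $\Psi(\overline\Omega_0)$ and the formal isotopy from $jZ'$ to $\Lambda_0$. So $e=\phi_T\Psi$ embeds $\Omega_0$ in $\mathcal J$, and $e(\Lambda_0)$ is formally isotopic in $\mathcal J$ to the zero section.

*Step 4: conclusion.* Taking $\mathcal J$ small, embed disjoint copies of it in $\Omega$ as neighbourhoods of the components of $\Lambda$. The copies of $e(\Lambda_0)$ form a link that is loose in $\Omega$ and formally isotopic to $\Lambda$. By Theorem 2.5(c), after composing the embeddings with a contact isotopy of $\Omega$, this link is $\Lambda$.

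Let $U$ be the union of the copies of $U_0$. Then $\Lambda$ is loose in $U$. The copies of $\Omega_0(\Lambda_0)$ are disjoint open subsets of $\Omega(\Lambda)$, so $\overline U(\Lambda)$ is immaterial in $\Omega(\Lambda)$. ∎

## 4. Applications

We now turn Section 3 into a criterion for non-orderability. Call a compact neighbourhood $A\subset Y$ of $\Lambda$ *$\Lambda$-immaterial* if $A(\Lambda)$ is immaterial in $Y(\Lambda)$. Subsets of $Y\setminus\Lambda$ are also subsets of $Y(\Lambda)$, and isotopies supported outside $A$ make sense in both manifolds. So the results of Section 3.1 can be used to enlarge $\Lambda$-immaterial sets.

**Proposition 4.1.** *Let $(L_-,L_+)$ be a pair of skeleta in $Y$, and let $\Lambda$ be an attaching link that is flexible in an open set $U$. If $\overline U\cup L_-$ is $\Lambda$-immaterial, then $Y(\Lambda)$ is not orderable.*

*Proof.* Let $A$ be a $\Lambda$-immaterial compact neighbourhood of $\overline U\cup L_-$. The set $K=(Y\setminus\operatorname{int}A)\cup\mathcal P$ is compact and misses $L_-$. Choose $T$ such that $\phi_t(K)\subset\mathcal P$ for $t\ge T$, and put
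$$H=\bigcup_{0\le t\le T}\phi_t(K).$$
Then $H$ is compact and forward-invariant, and $\phi_T(H)\subset\mathcal P$. Its complement $N$ is an open neighbourhood of $L_-$ contained in $A$.

There is a smooth isotopy $\Lambda_t$ of $\Lambda$ ending in $N$: perturb $\Lambda$ off $L_+$ by general position, and then apply the backward flow. Its trace $\Gamma$ has dimension at most $n\le2n-3$. Apply Proposition 3.3 to $A(\Lambda)$ and $\Gamma\setminus\operatorname{int}A$. We obtain a diffeomorphism $g$ of $Y$, equal to the identity on $A$, such that $A\cup g(\Gamma)$ is $\Lambda$-immaterial. Let $A'$ be a $\Lambda$-immaterial compact neighbourhood of this set.

The isotopy $g(\Lambda_t)$ stays in $\operatorname{int}A'$, starts at $\Lambda$, and ends in $N$. Since $\Lambda$ is flexible in $\operatorname{int}A'$, Theorem 2.5(a) gives a contact isotopy supported there which takes $\Lambda$ to a link $\Lambda^*\subset N$. It induces a contactomorphism $Y(\Lambda)\cong Y(\Lambda^*)$ equal to the identity on $Y\setminus A'$.

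By Lemma 2.3, $Y(\Lambda)$ has a dominant element supported in $Y\setminus A'$. Hence $Y(\Lambda^*)$ has a dominant element $f$ supported in $Y\setminus A'\subset H$.

Now follow $\phi_t$ for time $T$, and then follow the contraction of $\mathcal P$ for time $s$. This isotopy keeps $H$ inside $H$, which misses $\Lambda^*$. Cutting off its Hamiltonian extends it to $Y(\Lambda^*)$. The conformal factor of its final map tends to zero uniformly on $H$ as $s\to\infty$. Conjugating $f$ by this map therefore makes its Hamiltonian arbitrarily small, and Lemma 2.1 applies. ∎

**Corollary 4.2.** *Suppose that $Y$ has a pair of skeleta with $L_-$ loose. Then $Y(\Lambda)$ is non-orderable for every attaching link $\Lambda$, possibly empty, that is flexible in $Y$.*

*Proof.* After a small contact isotopy of the skeleta, $L_-^{\rm sub}$ misses $\Lambda$. Take $U$ from Proposition 3.6. By Corollary 3.2, $\overline U\cup L_-^{\rm sub}$ has a $\Lambda$-immaterial compact neighbourhood $A$.

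Apply Proposition 3.3 to $A(\Lambda)$ and $L_-\setminus\operatorname{int}A$. This gives a smooth isotopy $g_t$, supported outside $A$, such that $A\cup g_1(L_-)$ has a $\Lambda$-immaterial compact neighbourhood $A'$.

Now apply Theorem 2.5(a) to the loose Legendrian $L_-\setminus L_-^{\rm sub}$ in $Y\setminus L_-^{\rm sub}$. We obtain a contact isotopy $\psi_t$ of $Y$ with $\psi_1(L_-)\subset A'$. It may move $\Lambda$, but we use it only to replace the pair of skeleta by $(\psi_1L_-,\psi_1L_+)$. Since $\overline U\cup\psi_1(L_-)\subset A'$, Proposition 4.1 applies to the new pair. ∎

**Remark 4.3.** For $\Lambda=\varnothing$, the corollary says that an open book with a loose page skeleton supports a non-orderable contact structure. In [HS, Theorem 1.16] this is proved under an additional periodicity assumption on a Reeb flow.

## 5. Proof of the Main Results

**Theorem 1.1.** *The boundary of a flexible Weinstein domain $W$ of dimension $2n\ge6$ is not orderable.*

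*Proof.* Up to Weinstein homotopy, $W$ is obtained from a subcritical domain $W_0$ by attaching $n$-handles along a loose link $\Lambda$ [CE, Chapters 13 and 14]. By Cieliebak's splitting theorem [CE, Theorem 14.16], $\partial W_0$ is the ideal boundary $Y$ of $\widehat P\times\mathbb C$ for a Weinstein domain $P^{2n-2}$. Thus $\partial W\cong Y(\Lambda)$. By Lemma 2.7 and Corollary 4.2, it remains to arrange that $L_-=\operatorname{Skel}(P)\times\{-1\}$ is loose.

Attach the $(n-1)$-handles of $P$ last. The cores of the other handles form the subcritical complex $L_-^{\rm sub}$. Deform each $(n-1)$-handle so that its Liouville form is $-p\,dq$ over a small cube $D$ at the centre of its core. This does not change the contactomorphism type of $Y$.

Flowing outward, we find in $\widehat P$ one copy of $T^*D$ for each such handle. These copies are disjoint, and each meets the skeleton exactly in its zero section. Lemma 2.8, with $w$ replaced by $-w$, gives each Legendrian cell of $L_-$ a loose chart missing the rest of $L_-$. Hence $L_-$ is loose. ∎

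*Proof of Corollary 1.2.* Every Weinstein domain of dimension at least 6 carries a flexible Weinstein structure in the same almost symplectic class [CE, Theorem 13.1]. Apply Theorem 1.1 to it. The disc cotangent bundle of $S^n$ has $H_n=\mathbb Z$, so its flexible structure is a counterexample to the conjecture for each $n\ge3$. ∎

*Proof of Theorem 1.3.* A 0-handle adds a standard sphere, which is non-orderable. By induction, it suffices to treat surgery on a flexible attaching link $\Lambda$ of dimension at most $2n-6$ in a non-orderable manifold $Y$.

Choose a pair of skeleta. By Lemma A.1 below, $\Lambda$ is smoothly isotopic into an open set $\Omega$ such that $L_-$ is immaterial in $Y\setminus\overline\Omega$. By Theorem 2.5(a), after a contact isotopy of $\Lambda$ we may assume that it lies in $\Omega$ and is flexible there.

Take $U$ from Proposition 3.6. The sets $\overline U(\Lambda)$ and $L_-$ are immaterial in disjoint open subsets of $Y(\Lambda)$. So $\overline U\cup L_-$ is $\Lambda$-immaterial, and Proposition 4.1 finishes the proof. ∎

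## Appendix A. Transversality and traces of isotropic complexes

The following engulfing argument is the only source of the index condition in Theorem 1.3.

**Lemma A.1.** *Let $Y$ be non-orderable and let $L\subset Y$ be an isotropic complex. Then every closed submanifold of dimension at most $\min(n-1,2n-6)$ is smoothly isotopic to a submanifold $\Sigma\subset Y\setminus L$ such that $L$ is immaterial in $Y\setminus\Sigma$.*

*Proof.* Write $D_r$ for the closed disc of radius $r$. Choose a family of contactomorphisms $k_u$, $u\in D_2$, whose restriction to the unit circle is a negative loop. Define $F\colon D_2\times L\to Y$ by $F(u,z)=k_u^{-1}(z)$. Call $(u,z)$ *regular* if it is the only preimage of $F(u,z)$ and if $F$, restricted to the product of $D_2$ with the stratum of $z$, is an immersion there.

Contact vector fields span each tangent space, and we can perturb $k_u$ by them with arbitrary dependence on $u$. So Sard's theorem gives the usual dimension counts after a $C^1$-small perturbation; compare [CoM, §4]. Double points have distinct parameters $u$ and form a set of dimension at most $2(n+1)-(2n-1)=3$. Points where $F$ fails to be an immersion form a set of dimension at most 2.

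Multiply the family on the right by $k_0^{-1}$, so that $k_0=\mathrm{id}$. This affects neither regularity nor the Hamiltonian. The set
$$\mathcal S=\{(ru,z):0\le r\le1,\ (u,z)\text{ is not regular}\}$$
has dimension at most 4. Our dimension assumptions imply that a generic perturbation of the submanifold misses $F(\mathcal S)\cup L$.

Choose radii $2=r_0>r_1>\dots>r_m=1$. We isotope the submanifold, called $\Sigma$ at every stage, off $F(D_{r_j}\times L_j)$ by induction on $j$. Put $D=D_{r_{j-1}}$, and suppose that $\Sigma$ misses $F(D\times L_{j-1})$. After a small perturbation it also misses $F(\mathcal S)\cup L$. Then
$$C=F^{-1}(\Sigma)\cap(D\times L_j)$$
is a compact subset of $(D\setminus\{0\})\times(L_j\setminus L_{j-1})$. Since $C$ misses $\mathcal S$, all points on the outward radial rays from $C$ are regular.

Fix $r'\in(r_j,r_{j-1})$. Let $T$ be the part of these rays with $|u|\le r'$. It is a compact set of regular points. Hence $F$ embeds a neighbourhood $O$ of $T$ in $\operatorname{int}D\times(L_j\setminus L_{j-1})$. After shrinking $O$, there is an open set $O'\subset Y$ with $F^{-1}(O')\cap(D\times L_j)=O$.

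Multiply the outward radial field on $O$ by a non-negative cut-off function equal to 1 on $T$. Push it forward by $F$ and extend it to a vector field compactly supported in $O'$. Its flow preserves $F(D\times L_j)$, moves intersection points with $\Sigma$ only outward, and eventually carries all of them beyond radius $r_j$. This completes the induction.

At the end, $\Sigma$ misses $F(D_1\times L)=\bigcup_{|u|\le1}k_u^{-1}(L)$. The conclusion follows from Lemma 2.4. ∎
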